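\documentclass[11pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newcommand{\prf}{{\em Proof}. }
\newcommand{\qed}{\hspace*{\fill}$\Box$}

\newcommand{\kc}{{\cal C}}
\newcommand{\kd}{{\cal D}}
\newcommand{\kl}{{\cal L}}
\newcommand{\kn}{{\cal N}}
\newcommand{\ko}{{\cal O}}
\newcommand{\kr}{{\cal R}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\go}{{\mathfrak o}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\eps}{\varepsilon}

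\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\parindent0mm{\Large\bf Curves of bounded genus on Calabi-Yau threefolds}}

\bigskip

\bigskip

\bigskip

On a hyperbolic projective manifold the degree of a curve is at most a constant
times $2g-2$, where $g$ is its geometric genus. This is due to Demailly
\cite{Dem}, who calls manifolds with this property algebraically hyperbolic.
Calabi-Yau manifolds are expected not to be hyperbolic in either sense. The
classical approach is to look for rational curves on the manifold or on its
deformations, and this is the route to Kobayashi's conjecture proposed in
\cite{Huy}. For threefolds it succeeds when the K\"ahler cone has a suitable
boundary, e.g.\ if the Picard number exceeds $13$ \cite{HW}; see also
\cite{DF,LOP}. It gives nothing when the K\"ahler cone is a ray.

Hyperk\"ahler manifolds are not hyperbolic by Verbitsky \cite{Ver}, and Kamenova
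and Verbitsky \cite{KV} obtained the algebraic statement under assumptions on the
Picard group. The recent preprint \cite{OAI} proves that a compact K\"ahler
manifold without entire curves has ample canonical bundle. This leaves the stronger
algebraic statement open, for the equivalence of the two notions of hyperbolicity
is only conjectured (cf.\ \cite{JK}).

\bigskip

Here we prove the algebraic statement in dimension three. In fact, the genus can
be kept fixed. The main result (Thm.\ \ref{main}) is the following.

\medskip

{\it For every Calabi-Yau threefold $X$ there is an integer $\gamma\geq2$ such that
$X$ contains irreducible curves of geometric genus $\gamma$ and arbitrarily large
degree. They can be chosen not to lie in any given proper closed subset of $X$.}

\medskip

There is no assumption on the Picard number, and $X$ need not be general or have any
deformations. It follows that every projective threefold not of general type
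receives a Zariski dense set of maps of bounded genus and unbounded degree
(Thm.\ \ref{general}). In particular, {\it an algebraically hyperbolic smooth
projective threefold has ample canonical bundle}. The proof is algebraic and does
not use \cite{OAI}. It does not produce rational curves.

As in Mori's work \cite{Mori}, we reduce modulo $p$ and compose a curve with the
Frobenius morphism. This multiplies the degree by $p$ and preserves the genus. On a
Calabi-Yau threefold maps from curves have expected dimension zero, so an isolated
map lifts to characteristic zero. Lifting isolated maps, after attaching auxiliary
curves to make them isolated, is the method of Bogomolov, Hassett, and Tschinkel
\cite{BHT} and of Li and Liedtke \cite{LL} for rational curves on K3 surfaces.

Two difficulties have to be overcome. First, one needs rigid curves on an arbitrary
$X$. They are assembled from complete intersections in Sect.\ \ref{rigidsec}.
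Second, the auxiliary curves must not depend on $p$. For this we also attach curves
that move in a one-parameter family. Their obstruction is divisible by the smoothing
parameter of the node, and the quotient imposes a condition on the derivative of the
map. Sect.\ \ref{frob} shows that a bounded number of such conditions suffices, and
the lifting is carried out in Sect.\ \ref{liftsec}.

\section{Preparations}

\begin{definition}\label{CY}---
A Calabi-Yau threefold is a complex projective threefold $X$ with at most terminal
singularities such that $\omega_X\cong\ko_X$, $H^1(X,\ko_X)=0$, and the tangent
sheaf $T_X$ is slope stable.
\end{definition}

Every simply connected smooth projective threefold with trivial canonical bundle is
of this type, and stability does not depend on the polarization \cite{GKP}.
Singular $X$ are needed only in Sect.\ \ref{other}. The singularities are isolated,
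and $X^\circ$ denotes the smooth locus.

For the rest of this section $Y$ is a smooth threefold over an algebraically closed
field $k$, with a nowhere vanishing three-form $\Omega$. An {\it immersed curve} is
an unramified morphism $f:R\to Y$ from a connected projective nodal curve whose
components $R_i$ are smooth of genus at least two. So the two branches at a node
have distinct tangent lines in $Y$. The normal bundle $\kn_R$ is the dual of the
kernel of $f^*\Omega^1_Y\to\Omega^1_R$.

We use the usual deformation theory of the pair $(R,f)$. There are no infinitesimal
automorphisms. The local extensions of a deformation over a small extension with
kernel $I$ form a torsor under $\kn_R\otimes I$. Obstructions lie in $H^1(\kn_R)$,
which is the cokernel of $\Ext^1(\Omega^1_R,\ko_R)\to H^1(R,f^*T_Y)$. Moreover,
$\Omega(df,\cdot,\cdot)$ identifies $\det\kn_R$ with $\omega_R$. Hence $H^1(\kn_R)$
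is dual to $H^0(\kn_R)$.

Let $q\in R_i\cap R_j$ be a node, and let $w,w'$ be tangent vectors of its
branches. It defines a linear form on $\bigoplus H^0(\kn_{R_i})$ by
$$\lambda_q(u)=\Omega\big(w,w',u_i(q)-u_j(q)\big).$$

\begin{lemma}\label{normal}---
If the forms $\lambda_q$ are linearly independent, then $H^0(\kn_R)$ is their common
kernel.
\end{lemma}

\prf In suitable formal coordinates at a node, $R$ is given by $zz'=y=0$. A section
$\sigma$ of $\kn_R$ is a first order deformation $zz'=\eps a$, $y=\eps b$. On the two
branches it gives the normal fields $(a/z)\partial_{z'}+b\,\partial_y$ and
$(a/z')\partial_z+b\,\partial_y$ (cf.\ \cite{GHS}). Put $c_q=a(0)$ and use
$w=\partial_z$, $w'=\partial_{z'}$. The residue theorem for the one-forms
$\Omega(df,\sigma,u_i)$ on the $R_i$ yields $\sum c_q\lambda_q(u)=0$ for all $u$.
Hence all $c_q$ vanish. The sections with this property are exactly the collections
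of regular normal fields whose $\partial_y$-components agree at the nodes.\qed

\begin{definition}---
An immersed curve is rigid if $H^0(\kn_R)=0$. It is mobile if $H^0(\kn_R)$ is spanned
by one section $u\ne0$ and its deformations are unobstructed.
\end{definition}

If $Y$ is given as the closed fibre of a smooth scheme over a complete local ring
$\Lambda$, we require that deformations over Artinian $\Lambda$-algebras are
unobstructed. For rigid curves this is automatic.

\begin{lemma}\label{pole}---
Let $(R,f)$ be mobile and $P\in R$ a smooth point. Let $B$ be an Artinian local
$\Lambda$-algebra with residue field $k$, and $I\subset B$ an ideal with $\gm_BI=0$.
Let $\kr$ be a deformation of $R$ over $B$, and $\Phi$ a deformation of $f$ defined
on $\kr\setminus\{P\}$. Assume that, in \'etale coordinates on the target,
$\Phi-\pi/\zeta$ is regular at $P$, where $\zeta$ is a local parameter and
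$\pi\in T_{f(P)}Y\otimes I$. Then $\Omega(df,u,\pi)=0$ at $P$.
\end{lemma}

\prf Modulo $I$ we have a deformation of $(R,f)$ without a pole. Extend it to one
over $B$. It differs from $(\kr,\Phi)$ by a section $\sigma$ of $\kn_R\otimes I$ on
$R\setminus\{P\}$ with polar part $\pi/\zeta$. Now apply the residue theorem to
$\Omega(df,u,\sigma)$.\qed

\section{Rigid curves}\label{rigidsec}

Let $X$ be a Calabi-Yau threefold. We fix a very ample line bundle $L$ such that
$T_X$ is stable on the intersection of two general members of $|L|$. A suitable
power of any ample line bundle will do, by the restriction theorem of Mehta and
Ramanathan \cite{MR} (see \cite{BK} for normal varieties). Put $V=H^0(X,L)$,
$N=\dim V-1$, and $d=L^3$.

Subspaces of $V$ of dimension two and three are called pencils and nets. Such a
subspace is {\it good} if its base locus lies in $X^\circ$ and the differentials of a
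basis are independent at each base point. This condition is open and non-empty.

A good pencil $\ell$ cuts out a smooth curve $\Gamma_\ell$. We have $H^1(X,\ko_X)=0$
and, by Kawamata-Viehweg vanishing, $H^i(X,L^{-j})=0$ for $i\leq2$, $j\geq1$. So the
Koszul complex shows that $\Gamma_\ell$ is connected and that
$H^0(\Gamma_\ell,L)=V/\ell$. Its genus is $g=d+1$ and its normal bundle is
$\ell^*\otimes L$. We identify
$$H^0(\kn_{\Gamma_\ell})=\Hom(\ell,V/\ell),\qquad \alpha(s)=ds(\alpha).$$

A {\it crossing} $q=(\ell,m,x)$ consists of two good pencils and a point
$x\in\Gamma_\ell\cap\Gamma_m$ at which the tangent lines are distinct. There are
$s\in\ell$ and $s'\in m$ with $ds=ds'\ne0$ at $x$, and up to a non-zero factor
\begin{equation}\label{cross}
\lambda_q(\alpha_\ell,\alpha_m)=\big(\alpha_\ell(s)-\alpha_m(s')\big)(x).
\end{equation}
Suppose that $\ell\cap m=\IC s$ and that the net $\ell+m$ is good. Its $d$ base points
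are crossings with $s=s'$, and they form a reduced divisor of $L$ on $\Gamma_\ell$.
Therefore the $d$ forms $\lambda_q$ all vanish if and only if
\begin{equation}\label{inc}
\alpha_\ell(s)\equiv\alpha_m(s)\quad{\rm mod}\ \ell+m.
\end{equation}

Let $\kl$ be a finite set of good pencils. A family $\alpha=(\alpha_\ell)_{\ell\in\kl}$
{\it preserves incidences} if (\ref{inc}) holds for all pairs in $\kl$ that span a
good net. Every $A\in\End(V)$ induces such a family. We call $\kl$ {\it rigid} if the
forms $\lambda_q$ of all its crossings have no common zero $\alpha\neq0$.

Given a basis $e_0,\ldots,e_N$ of $V$, we can speak of integral vectors and rational
subspaces. Let $\kl_j$ be the set of good pencils spanned by two integral vectors
whose coordinates have absolute value at most $j$.

\begin{lemma}\label{ruler}---
There is an $n$, independent of the basis, with the following property. For $j\geq n$,
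a family on $\kl_j$ that preserves incidences and vanishes on $\kl_n$ is zero.
\end{lemma}

\prf The pairs and triples in $V$ that do not span a good pencil or net form closed
sets. Let $b$ bound the degrees of their equations and put $n=2b+2$. It suffices to
pass from $\kl_j$ to $\kl_{j+1}$ for $j\geq n$.

Let $\ell\in\kl_{j+1}$, and let $s$ be one of its two integral generators. The vectors
$t$ for which $\langle s,t\rangle$ is a good pencil and $\ell+\IC t$ is a good net
form a non-empty open set. It contains the complement of a hypersurface of degree at
most $2b$. The integral $t$ for which the coordinates of $t$ and $s-t$ are bounded by
$j$ form a grid with at least $j$ values in each coordinate. Such a grid lies on no
hypersurface of degree at most $2b+1$. So it contains two vectors $t,t'$ in our open
set with $t'\notin\ell+\IC t$. The pencils $\langle t,s-t\rangle$ and
$\langle t',s-t'\rangle$ belong to $\kl_j$, and (\ref{inc}) gives
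$\alpha_\ell(s)\in(\ell+\IC t)\cap(\ell+\IC t')=\ell$. Hence $\alpha_\ell=0$.\qed

\begin{proposition}\label{rigidconf}---
There is a basis of $V$ for which $\kl_j$ is rigid for all large $j$.
\end{proposition}

\prf We first show that only linear maps preserve incidences. Every rational point of
$\IP^N$ can be constructed from the points $e_i$ and $e_0+e_i$ by repeatedly
intersecting two distinct lines that join points constructed earlier. In the planes
$\langle e_0,e_i,e_j\rangle$ this is the classical M\"obius net. A point $s$ with
three or more non-zero coordinates $s_i$ is the intersection of two of the lines
$\langle e_i,s-s_ie_i\rangle$, which gives the general case by induction.

Let $\Sigma$ be a finite set of points, containing the initial ones, within which all
points with integral coordinates bounded by $n$ are constructed in this way. Let
$\kl(\Sigma)$ be the set of lines joining two points of $\Sigma$. For a general basis
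of $V$ all lines and planes spanned by points of $\Sigma$ are good.

Let $\alpha$ preserve incidences on $\kl(\Sigma)$ and let $[s]\in\Sigma$. Each
$\ell\ni s$ in $\kl(\Sigma)$ defines an affine line $\alpha_\ell(s)+\ell/\IC s$ in
$V/\IC s$. These lines meet pairwise by (\ref{inc}), and they are not coplanar. So they
have a unique common point $\delta(s)$. Subtracting an endomorphism, we achieve
$\delta(e_i)=0$. Then $\delta(e_0+e_i)$ is a multiple of $e_i$, and subtracting a
diagonal endomorphism makes it zero. If $\delta$ vanishes at two points, then $\alpha$
vanishes on their join. If $\alpha$ vanishes on two lines through $s$, then
$\delta(s)=0$. Following the construction of $\Sigma$ we find $\alpha=0$. Thus the
original $\alpha$ is induced by an endomorphism. By Lemma \ref{ruler} the same holds
for all families on $\kl_j$ that preserve incidences, as soon as
$\kl(\Sigma)\subset\kl_j$.

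\medskip

Next we show that an endomorphism $A$ with $\lambda_q(A)=0$ for all crossings $q$ on
$X$ is a scalar. Let $\sigma\in V$ vanish to second order at $x\in X^\circ$. For general
sections $s,t,t'$ vanishing at $x$, the pencils $\langle s,t\rangle$ and
$\langle s-\sigma,t'\rangle$ are good and cross at $x$. So $(A\sigma)(x)=0$ by
(\ref{cross}). This means that the vector field of $A$ on the ambient projective space
is tangent to $X$. Since $T_X$ is stable, it vanishes on $X$. Since $X$ is irreducible
and spans the ambient space, $A$ is a scalar. Hence there are $M=\dim{\rm PGL}(V)$
crossings whose forms are a basis of $(\End(V)/\IC)^*$.

\medskip

It remains to make these crossings rational. Let $G={\rm Gr}(2,N+1)$. The variety $J$
of crossings is smooth of dimension $2\dim G-1$. Its tangent space at $q$ is the
kernel of $\lambda_q$. Let $P$ be the variety of bases $\beta:\IC^{N+1}\to V$, up to
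scalars, that are general in the above sense. Consider
$$P\times J^M\longrightarrow(G\times G)^M,\qquad
\big(\beta,(\ell_i,m_i,x_i)_i\big)\longmapsto(\beta^{-1}\ell_i,\beta^{-1}m_i)_i.$$
Source and target have the same dimension. A vector in the kernel of the differential
is given by an $A\in\End(V)/\IC$ with $\lambda_{q_i}(A)=0$ for all $i$. So the map is
\'etale on the non-empty open set where the $\lambda_{q_i}$ form a basis. The image of
this set is open and therefore contains a rational point.

For the corresponding basis the pencils $\ell_i,m_i$ lie in $\kl_j$ for large $j$. A
common zero of all the forms $\lambda_q$ of $\kl_j$ preserves incidences, so it comes
from an endomorphism. The crossings $q_i$ force this to be a scalar.\qed

\bigskip

We fix such a basis. Many curves of $\kl_j$ pass through the same point, so their
union is not nodal. This is repaired by passing to \'etale covers. The counting of
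torsion points below is an argument of Raynaud \cite{Ray}.

\begin{lemma}\label{glue}---
Consider a finite family of good pencils, possibly with repetitions, and a set of
crossings between its members whose forms $\lambda_q$ are linearly independent. Then
there are connected \'etale covers $\tilde\Gamma_\ell\to\Gamma_\ell$ which can be glued
to a nodal curve $R$, with one node for each chosen crossing, such that $H^0(\kn_R)$ is
the common kernel of the $\lambda_q$ in $\bigoplus\Hom(\ell,V/\ell)$. Every point of
$\Gamma_\ell$ has a preimage in $\tilde\Gamma_\ell$ that is not a node.
\end{lemma}

\prf The degree of $L$ on $\Gamma=\Gamma_\ell$ is $g-1$. Hence
$\Theta=\{\xi\,|\,H^0(\Gamma,L\otimes\xi)\ne0\}$ is a theta divisor in
${\rm Pic}^0(\Gamma)$. Let $\nu$ be a prime, and let $H$ be the intersection of $g-1$
general members of $|3\Theta|$ through $0$. Then $[\nu]^{-1}H$ meets $\Theta$ properly
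and contains all $\nu$-torsion points. So at most $3^{g-1}g!\,\nu^{2g-2}$ of them lie
on $\Theta$. There are more than $\nu^{2g-1}$ subgroups of order $\nu$. For large $\nu$
one of them has no non-zero element on $\Theta$, and the associated cyclic cover
satisfies $H^0(\tilde\Gamma,L)=H^0(\Gamma,L)$.

Take $\nu$ larger than the number of crossings. Then the crossings can be lifted to
distinct points of the covers without exhausting any fibre. Lemma \ref{normal}, applied
to each connected component of $R$, gives the claim.\qed

\bigskip

We can now collect the curves that will be used. An immersed curve is said to
{\it pass through} $(x,w)$, where $w\in T_xX$, if it has a marked smooth point over $x$
with tangent vector $w$. The marked point is again called $x$. For a mobile curve with
$u(x)\neq0$ we let $\Pi\subset T_xX$ be the plane spanned by $w$ and $u(x)$.

\begin{proposition}\label{supply}---
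There is a curve $C=\Gamma_{\ell_0}$ on which $T_X$ is stable, together with $20g$
distinct points $x\in C$ and four vectors $w\in T_xX$ at each of them, such that the
following holds. Here $\tau$ is a tangent vector of $C$ at $x$.

i) Any three of the five vectors $\tau,w$ at $x$ are linearly independent.

ii) Through each $(x,w)$ there passes a rigid curve.

iii) Through each $(x,w)$ there pass two mobile curves with $u(x)\ne0$, whose planes
$\Pi$ are distinct and do not contain $\tau$.
\end{proposition}

\prf Take a general rational pencil $\ell_0$ with rational basis $s_1,s_2$. For the
points $x$ take base points of good rational nets $\ell_0+\IC t$. For general rational
numbers $a,b$ the pencil $m$ spanned by $\sigma_1=s_1-at$ and $\sigma_2=s_2-bt$ is good.
In the coordinates $(ds_1,ds_2,dt)$ on $T_xX$ we have $\tau=(0,0,1)$, and $w=(a,b,1)$
is tangent to $\Gamma_m$. Four general choices of $(a,b)$ give {\it i)}.

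The pencil $m$ lies in a rigid set $\kl_j$. Choose a basis among the forms of its
crossings, apply Lemma \ref{glue}, and keep the connected component that contains
$\tilde\Gamma_m$. This gives {\it ii)}.

For {\it iii)} choose general rational vectors $t_1,t_1',t_2$ and a rigid set $\kl_j$
containing $\langle\sigma_1,t_1\rangle$, $\langle\sigma_1,t_1'\rangle$, and
$\langle\sigma_2,t_2\rangle$. Add a new copy of $m$, and consider the base points of the
nets it spans with these three pencils. By (\ref{inc}), the common kernel of their forms
in $\Hom(m,V/m)$ is spanned by the element $u$ with $u(\sigma_1)=0$ and
$u(\sigma_2)=t_2$. Choose a maximal set of these crossings that is independent on
$\Hom(m,V/m)$, and add a basis of crossings for $\kl_j$. Lemma \ref{glue} yields a curve
$R$, which we may take connected, with $H^0(\kn_R)=\IC u$.

For small $c$ the pencil $\langle\sigma_1,\sigma_2+ct_2\rangle$ still spans good nets
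with the three fixed pencils. The crossings and the \'etale cover deform along with it.
So $u$ is tangent to a one-parameter family, and $R$ is mobile. As $t_2(x)\ne0$, we have
$u(x)\neq0$ and $\Pi=\ker d\sigma_1$. Exchanging the indices gives a second curve with
$\Pi=\ker d\sigma_2$. Neither plane contains $\tau$, because $ab\ne0$.\qed

\section{The Frobenius morphism}\label{frob}

Let now $k$ be algebraically closed of characteristic $p$. Assume that the data of
Prop.\ \ref{supply} are given in a smooth threefold $Y$ over $k$ with a nowhere vanishing
three-form. In particular, $E=T_Y|_C$ is stable of degree zero, and $\kn_C$ is the sum of
two line bundles of degree $g-1$.

Let $F:C'\to C$ be the $k$-linear Frobenius morphism, so that $C=C'^{(p)}$. We identify
the points of the two curves and write $K=\omega_{C'}$. The bundle $F^*E$ carries the
canonical connection $\nabla$, whose sheaf of horizontal sections is $E$. The following
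estimate is a form of a well-known one, cf.\ \cite{SB}.

\begin{lemma}\label{wronski}---
A line bundle $M\subset F^*E$ has degree at most $2g-2$, and the same holds for $F^*E^*$.
If $M\subset F^*E_1$ for a proper subbundle $E_1\subset E$, then $\deg M\leq g-1-p/2$.
\end{lemma}

\prf The derivatives of a rational section $\theta$ of $M$ span a horizontal subbundle of
some rank $\rho$. By Cartier descent it is $F^*E'$ for a subbundle $E'\subset E$. The
Wronskian $\theta\wedge\nabla\theta\wedge\ldots\wedge\nabla^{\rho-1}\theta$ defines a
non-zero map $M^\rho\to F^*\det E'\otimes K^{\rho(\rho-1)/2}$. Hence
$$\rho\deg M\leq p\deg E'+\rho(\rho-1)(g-1).$$
In general $\deg E'\leq0$. If $M\subset F^*E_1$, then $\rho\leq2$ and
$\deg E'\leq-1$.\qed

\bigskip

So a non-zero section of $F^*E\otimes K$ or of $F^*E^*\otimes K$ has at most $4g-4$
zeros, and $h^0(F^*E)\leq3(2g-1)$.

The role of the normal bundle of $C'\to Y$ is played by the sheaf
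$$Q=F_*F^*E\,/\,T_C$$
on $C$. It contains $\kn_C=E/T_C$ and has Euler characteristic zero. Thus
$$0<r:=h^0(Q)=h^1(Q)\leq h^0(F^*E)+3g-3<9g.$$
A section $v\in H^0(Q)$ has values $v(x)\in T_xY/k\tau$ and a derivative
$\nabla v\in H^0(F^*E\otimes K)$. If $\nabla v=0$, then $v\in H^0(\kn_C)$. By Serre
duality $H^1(Q)^*$ is the space $W$ of all $\eta\in H^0(F^*E^*\otimes K)$ that annihilate
the image of $H^1(C,T_C)$ in $H^1(C',F^*E)$.

A rigid or mobile curve from Prop.\ \ref{supply} through $(x,w)$ defines linear forms
$\mu$ on $W$ and $\lambda$ on $H^0(Q)$. After trivializing $K$ at $x$ they are
$$\mu(\eta)=\eta(x)(w),\qquad
\lambda(v)=\left\{\begin{array}{ll}
\Omega\big(\tau,w,v(x)\big)&\mbox{if the curve is rigid,}\\[1mm]
\Omega\big(w,u(x),\nabla v(x)\big)&\mbox{if it is mobile.}
\end{array}\right.$$

\begin{proposition}\label{select}---
Among the curves of Prop.\ \ref{supply} there are $R_1,\ldots,R_r$, passing through
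$(x_j,w_j)$ with distinct points $x_j$, such that $\mu_1,\ldots,\mu_r$ is a basis of
$W^*$ and $\lambda_1,\ldots,\lambda_r$ is a basis of $H^0(Q)^*$.
\end{proposition}

\prf Suppose that fewer than $r$ curves have been chosen. Pick $\eta\ne0$ and $v\neq0$
in the common kernels of their forms. It suffices to find a curve through a new point
with $\mu(\eta)\ne0$ and $\lambda(v)\ne0$.

The section $\eta$ has at most $4g-4$ zeros. So does $\nabla v$ if it is non-zero, and
otherwise $v$ has at most $g-1$ zeros. Fewer than $9g$ of the $20g$ points have been
used. Hence there is a new point $x$ with $\eta(x)\neq0$, and with $\nabla v(x)\ne0$ in
the first case and $v(x)\ne0$ in the second.

At most two of the four vectors $w$ are annihilated by $\eta(x)$. In the first case at
most one is proportional to $\nabla v(x)$. For a remaining $w$, one of the two planes
$\Pi$ does not contain $\nabla v(x)$, and we take the corresponding mobile curve. In the
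second case $\Omega(\tau,w,v(x))$ vanishes for at most one $w$, and we take the rigid
curve for a remaining one.\qed

\begin{remark}---
The image of $v$ in $F^*\kn_C$ is a section of a bundle whose degree grows with $p$. We
therefore have no bound for the zeros of $v$ that is independent of $p$, and rigid
curves alone would not suffice. The derivative $\nabla v$ does have boundedly many zeros.
\end{remark}

\section{Lifting to characteristic zero}\label{liftsec}

We keep the notation of Sect.\ \ref{frob}. Assume in addition that $Y$ is the closed
fibre of a smooth scheme over a complete regular local ring $\Lambda$ with residue field
$k$. Attach the curves of Prop.\ \ref{select} to $C'$ at the points $x_j$. This gives a
stable curve and a morphism
$$\varphi:D=C'\cup R_1\cup\ldots\cup R_r\longrightarrow Y,\qquad\varphi|_{C'}=F.$$

\begin{proposition}\label{lift}---
The pair $(D,\varphi)$ has a formal deformation over a local domain $\Lambda'$ that
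contains $\Lambda$ and is finite over it.
\end{proposition}

\prf We exhibit a closed subscheme of the deformation space that has dimension at least
$\dim\Lambda$ and zero-dimensional closed fibre.

\medskip

{\it Step 1. A smooth ambient space.} Let $\kd$ be the universal deformation of $D$ over
$\Lambda$. Its base is smooth of relative dimension $3p_a(D)-3$. At the node $x_j$ it is
given by $zz'=\eps_j$, where $z$ is a coordinate on $C'$ and $z'$ one on $R_j$. The
$\eps_j$ are part of a system of coordinates on the base.

We shall allow the map to have poles. Choose distinct smooth points $P_a\in D$, local
parameters $\zeta_a$ on $\kd$ at these points, and vectors
$\pi_a\in T_{\varphi(P_a)}Y$, as follows. On each mobile $R_j$ take one point $P_j$ with
$\Omega(d\varphi,u,\pi_j)\ne0$. Then the polar part $\pi_j/\zeta_j$ spans
$H^1(\kn_{R_j})$. On $C'$ take enough points for the $\pi_a/\zeta_a$ to span
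$H^1(C',F^*E(-\sum x_j))$. Let $m$ be the total number of points. Let
$T'\supset\varphi^*T_Y$ be the bundle of sections that may have these polar parts. Fix
\'etale coordinates on the target near each $\varphi(P_a)$, and lift $\pi_a$ to
$\Lambda^3$.

Consider the following functor on Artinian local $\Lambda$-algebras $A$ with residue
field $k$. An $A$-point consists of a deformation $\kd_A$ of $D$, elements $c_a\in\gm_A$,
and a deformation $\Phi$ of $\varphi$ on $\kd_A\setminus\{P_a\}$ such that
$\Phi-c_a\pi_a/\zeta_a$ is regular at $P_a$ for all $a$. There are no automorphisms, and
the functor is pro-represented by a complete local ring $\tilde O$ by Schlessinger's
criterion \cite{Sch}. The deformations of $(D,\varphi)$ itself are defined by the
equations $c_a=0$.

For a given extension of $\kd_A$ over a small extension, the local extensions of $\Phi$
form a torsor under $T'$. So the obstruction lies in $H^1(D,T')$. Changing the extension
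of the curve changes it through the natural map $\Ext^1(\Omega_D^1,\ko_D)\to H^1(D,T')$.
This map is surjective even on the subspace where all $\eps_j$ vanish. Indeed,
$H^1(D,T')=\bigoplus H^1(R_j,T')$ by the choice of the points on $C'$. The deformations of
$R_j$ surject onto $H^1(R_j,T')$, because $H^1(\kn_{R_j})$ is zero or is killed by the
pole at $P_j$. Hence $\tilde O$ is a power series ring over $\Lambda$, and the $\eps_j$
can be taken among the variables. The number of variables is
$$3p_a(D)-3+\chi(D,T')=m.$$

\medskip

{\it Step 2. Dividing by the smoothing parameters.} Fix \'etale coordinates on the target
centred at $x_j$. At this node, a point of $\tilde O$ with values in an Artinian ring $B$
has an expansion
\begin{equation}\label{neck}
\Phi=\Phi_0+\sum_{i\geq1}a_iz^i+\sum_{i\geq1}b_iz'^i,\qquad\Phi_0,a_i,b_i\in B^3.
\end{equation}
Modulo $\gm_B$ we have $a_1=0$, because $dF=0$, and we may assume $b_1=w_j$.

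The open part of $\kd_B$ supported on $R_j\setminus\{x_j\}$ extends to a deformation
$\kr_j$ of $R_j$. To define it, substitute $z=\eps_j/z'$ and call a function regular at
$x_j$ if its expansion in $B((z'))$ lies in $B[[z']]$. On $\kr_j$ the map $\Phi$ has the
polar part $\sum a_i\eps_j^iz'^{-i}$ at $x_j$.

Let $R_j$ be mobile, so that there is also the pole $c_j\pi_j/\zeta_j$ at $P_j$. We apply
Lemma \ref{pole} to $\kr_j$ three times.

\smallskip

{\it a)} If $\eps_j=0$ in $B$, there is no pole at $x_j$. The lemma shows that
$c_j\in\gm_B^i$ implies $c_j\in\gm_B^{i+1}$, so $c_j=0$. Consequently
$$c_j=\eps_jG_j\quad\mbox{for some }G_j\in\tilde O.$$

{\it b)} Take $B=k[\eps]/(\eps^2)$ and a point with $\eps_j=\eps$. Since $a_1\eps=0$, there
is again no pole at $x_j$, and $c_j=0$. So $G_j$ is not a unit.

\smallskip

{\it c)} Consider an $A$-point with $\eps_j=0$, $G_j=0$, and $\gm_Aa_1=0$. Extend it to
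$B=A[\eps]/(\eps^2)$ by sending the variable $\eps_j$ to $\eps$. Then $c_j=0$, and the only
pole on $\kr_j$ is $\eps a_1/z'$. The lemma gives
\begin{equation}\label{deriv}
\Omega\big(w_j,u(x_j),a_1\big)=0.
\end{equation}

Let $O$ be the quotient of $\tilde O$ by the $G_j$ for the mobile curves and the $c_a$ for
the points on $C'$. These are $m$ non-units, so $\dim O\geq\dim\Lambda$. All $c_a$ vanish
in $O$, so $O$ carries a formal deformation of $(D,\varphi)$ without poles.

\medskip

{\it Step 3. The closed fibre of $O$ is zero-dimensional.} Let $O/\gm_\Lambda O\to k[[t]]$
be a local homomorphism of $k$-algebras. We have to show that the induced deformation
$(\kd,\Phi)$ is trivial. Call it {\it standard} over $A=k[t]/(t^n)$ if the following holds
over $A$.

\smallskip

i) All $\eps_j$ vanish, so that $\kd$ is glued from pointed curves $\kc'$ and $\kr_j$.

ii) The pointed maps $(\kr_j,x_j,\Phi)$ are trivial deformations.

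iii) On $\kc'$ we have $\Phi=\theta\circ F$. Here $F:\kc'\to\kc'^{(p)}$ is the relative
Frobenius, and $\theta:\kc'^{(p)}\to C_A$ is an isomorphism of pointed curves that reduces
to the identity.

\smallskip

This is true for $n=1$. Assume it for $n$, and pass to $A'=k[t]/(t^{n+1})$. Write
$\eps_j=\kappa_jt^n$ with $\kappa_j\in k$. Over the affine curve
$C'\setminus\{x_1,\ldots,x_r\}$ we can extend $\theta$ to an isomorphism $\theta'$ over $A'$.
There
$$\Phi=\theta'\circ F+t^n\tilde v$$
for a section $\tilde v$ of $F^*E$.

Let $\psi$ be a formal parametrization of $C$ at $x_j$. Over $A$ we have $\Phi_0=0$ and
$\sum a_iz^i=\psi(h(z^p))$, for a power series $h$ without constant term. Lift $h$ to such a
series over $A'$. Then
$$\Phi_0+\sum a_iz^i=\psi(h(z^p))+t^n\beta_j(z),\qquad\beta_j\in k[[z]]^3.$$
In particular, $\Phi_0=t^n\beta_j(0)$ and $a_1=t^n\beta_j'(0)$. Substituting
$z'=\kappa_jt^n/z$ in (\ref{neck}) yields
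\begin{equation}\label{laurent}
\tilde v=\beta_j(z)+\kappa_j\,w_j/z+F^*\xi_j.
\end{equation}
Here $\xi_j$ is the formal Laurent vector field on $C$ by which the two extensions $h$ and
$\theta'$ of $\theta$ differ.

Let $\eta\in W$. The residues of $\eta(\tilde v)$ at the points $x_j$ add up to zero. So do
those of the $\eta(F^*\xi_j)$, because $\eta$ annihilates the class of $(\xi_j)$ in
$H^1(C,T_C)$. Hence $\sum\kappa_j\mu_j=0$, and all $\kappa_j$ vanish by Prop.\ \ref{select}.
This is i) over $A'$.

By (\ref{laurent}), $\tilde v$ now defines a global section $v$ of $Q$ with
$$v(x_j)\equiv\beta_j(0)\ \ {\rm mod}\ k\tau,\qquad\nabla v(x_j)=\beta_j'(0).$$
The deformation of $R_j$ over $A'$ is given by $t^nu_j$ for some $u_j\in H^0(\kn_{R_j})$, and
$\beta_j(0)\equiv u_j(x_j)$ modulo $kw_j$. If $R_j$ is rigid, then $\beta_j(0)\in kw_j$, and so
$\lambda_j(v)=0$. If $R_j$ is mobile, then $\lambda_j(v)=0$ by (\ref{deriv}). Thus $v=0$, again
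by Prop.\ \ref{select}.

It follows that $\beta_j(0)\in k\tau$. This vector also lies in $kw_j$ or in the plane $\Pi_j$,
and neither contains $\tau$. So $\beta_j(0)=0$. Then $u_j=0$, since $u(x_j)\ne0$ for a mobile
curve. The marked point of $R_j$ does not move either, as its image is constant and $R_j$ is
immersed. This is ii) over $A'$.

Finally, $v=0$ means that $\tilde v=F^*\xi$ for a vector field $\xi$ on the affine curve.
Correct $\theta'$ by $t^n\xi$, so that $\Phi=\theta'\circ F$. By (\ref{laurent}) we have
$F^*(\xi-\xi_j)=\beta_j$, so $\xi-\xi_j$ is regular and vanishes at $x_j$. Hence the corrected
$\theta'$ extends over the $x_j$ and respects the marked points. This is iii) over $A'$.

So the deformation is standard for all $n$. The formal pointed curve $\kc'$ is classified by
power series in $t$, and its Frobenius twist is classified by their $p$-th powers. The twist is
trivial, hence so is $\kc'$. Then $\theta$ is an infinitesimal automorphism of $C$, i.e.\ the
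identity. Therefore $(\kd,\Phi)$ is trivial.

\medskip

We have shown that $O/\gm_\Lambda O$ is Artinian, so $O$ is finite over $\Lambda$. As
$\dim O\geq\dim\Lambda$, some prime ideal of $O$ lies over $(0)$. Take for $\Lambda'$ the
quotient by this ideal.\qed

\section{Calabi-Yau threefolds}

\begin{theorem}\label{main}---
Let $X$ be a Calabi-Yau threefold. There is an integer $\gamma\geq2$ such that, for every proper
closed subset $Z\subset X$, there are irreducible curves in $X$ of geometric genus $\gamma$ and
arbitrarily large degree that are not contained in $Z$.
\end{theorem}

\prf Fix the finitely many curves of Prop.\ \ref{supply}. Let $g_1$ be the largest of their
arithmetic genera, and put $\gamma_0=g+9gg_1$. It suffices to find, for each $Z$, curves of
unbounded degree not contained in $Z$ whose geometric genus lies between $2$ and $\gamma_0$.
Indeed, if each of these finitely many genera failed for some $Z$, they would all fail for the
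union.

We may assume that $Z$ is a reduced surface. Let $\hat Z\subset{\rm Gr}(2,T_{X^\circ})$ be the
closure of the set of tangent planes of $Z$ at its smooth points. It is birational to $Z$, so its
fibre over the generic point of $C$ is finite, possibly empty.

Spread out $X$, $L$, the three-form, $Z$, $\hat Z$, and the data of Prop.\ \ref{supply} over a
finitely generated ring $S\subset\IC$ that is smooth over $\IZ$. The properties in Prop.\
\ref{supply} are open, including stability of $T_X|_C$ and smoothness over $S$ of the deformation
spaces of the mobile curves. After localizing $S$ they hold in every geometric fibre. We may also
assume that in all fibres the length of $\hat Z$ over the generic point of $C$ is bounded by a
constant.

Choose a closed point of ${\rm Spec}\,S$ of large characteristic $p$, and let $\Lambda$ be the
completion of the strict henselization of its local ring. Prop.\ \ref{lift} gives a formal
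deformation of $(D,\varphi)$ over $\Lambda'$, where $p_a(D)\leq\gamma_0$. It is algebraic by
Grothendieck's existence theorem. We pull it back to a complete discrete valuation ring $\go$
that dominates $\Lambda'$ and has algebraically closed residue field $\kappa$. We may assume that
the components of the generic fibre of $\Phi:\kd\to X_\go$ are geometrically irreducible. We may
also assume that $\go$ has the cardinality of the continuum, so that it embeds into $\IC$ over $S$.

Let $B$ be the component of the generic fibre whose closure contains $C'$. Its geometric genus is
at most $\gamma_0$, and $\deg\Phi^*L|_B\geq pd$. The closure of the curve $B_0=\Phi(B)$ contains
$C_\kappa$. So the stable limit of the map from the normalization of $B_0$ has a component that
dominates $C_\kappa$, and the geometric genus of $B_0$ is at least $g\geq2$. By the Hurwitz formula
this genus is at most $\gamma_0$, and $B\to B_0$ has degree less than $\gamma_0$. Hence
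$$\deg B_0\geq pd/\gamma_0.$$

It remains to show that $B_0\not\subset Z$ for large $p$. Suppose the contrary. For reasons of
degree, $B_0$ is not contained in the singular locus of $Z$. The local ring of $\kd$ at the generic
point of $C'$ is a discrete valuation ring, and a uniformizer $\varpi$ of $\go$ generates its maximal
ideal. Write $d\Phi=\varpi^e\theta$ with $\theta\not\equiv0$ modulo $\varpi$. The reduction
$\bar\theta$ is a non-zero rational section of $F^*E\otimes K$, regular away from the $x_j$. At $x_j$,
the expansion (\ref{neck}) gives
$$\frac{d\Phi}{dz}=\sum ia_iz^{i-1}-\sum ib_i\eps_j^iz^{-i-1},\qquad b_1\not\equiv0\ \ {\rm mod}\ \varpi.$$
If $\eps_j\neq0$, the coefficient of $z^{-2}$ has smaller valuation than those of all higher poles. So
in any case $\bar\theta$ has at most a double pole. It therefore generates a line bundle $M\subset F^*E$
with
$$\deg M\geq-(2g-2)-2r>-20g.$$

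On the other hand, the tangent planes of $Z$ along $B_0$ contain the image of $d\Phi$. By properness
they specialize to a $\kappa(C')$-point of $\hat Z$ over the generic point of $C$, which is a plane
containing $M$. The extension $\kappa(C')/\kappa(C)$ has prime degree $p$, and the fibre of $\hat Z$
has bounded length. So for large $p$ this point is defined over $\kappa(C)$. Thus $M\subset F^*E_1$ for
a subbundle $E_1\subset E$ of rank two. Lemma \ref{wronski} gives $\deg M\leq g-1-p/2$, a contradiction
for large $p$.\qed

\section{Other varieties}\label{other}

We call a complex projective variety $X$ {\it unbounded} if there is a $\gamma$ with the following
property. For every proper closed subset $Z\subset X$, the maps $B\to X$ from smooth connected projective
curves of genus at most $\gamma$, with image not contained in $Z$, have unbounded degree. The Kodaira
dimension $\kappa(X)$ is that of a resolution.

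\begin{theorem}\label{general}---
Let $X$ be a projective variety that is not of general type. If $\dim X\leq3$, or if
$\kappa(X)\geq\dim X-3$, then $X$ is unbounded.
\end{theorem}

\prf We use three simple facts.

First, unboundedness passes to the target of a dominant generically finite rational map. For on a resolution
of the map the pull-backs of the two polarizations are big, so they give comparable degrees to all curves not
contained in some proper closed subset.

Second, $X$ is unbounded if the very general fibres of a fibration of $X$ are. For by uncountability one
$\gamma$ works for a Zariski dense set of fibres.

Third, $\IP^1$ and abelian varieties of positive dimension are unbounded. Use the maps $z\mapsto z^n$, and
multiplication by $n$ followed by a translation, respectively.

In particular, uniruled varieties are unbounded. In dimension at most three this covers $\kappa=-\infty$
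\cite{Kol}. The Iitaka fibration reduces the remaining cases to $\kappa(X)=0$ and $1\leq\dim X\leq3$. Curves
are then elliptic. A surface is dominated by an abelian surface or a K3 surface, and a K3 surface is dominated
by an elliptic surface \cite{MM}.

A threefold with $\kappa=0$ is birational to a terminal threefold with numerically trivial canonical class
\cite{Kol}. By \cite[Thm.\ 1.3]{GKP} the latter has a finite cover $A\times\tilde X$, \'etale in codimension one,
where $A$ is an abelian variety, $H^1(\tilde X,\ko)=0$, and $T_{\tilde X}$ is a direct sum of stable sheaves with
trivial determinants. If $\dim A>0$, we are done.

Otherwise $\tilde X$ is a terminal threefold with trivial canonical bundle. If there were several summands, one
of them would have rank one and would give a vector field. As $H^1(\tilde X,\ko)=0$, the group
${\rm Aut}^0(\tilde X)$ is linear, so $\tilde X$ would be uniruled, which is absurd. Hence $\tilde X$ is a
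Calabi-Yau threefold in the sense of Def.\ \ref{CY}, and Thm.\ \ref{main} applies.\qed

\begin{corollary}---
i) If a projective threefold satisfies Demailly's inequality for all curves not contained in some proper closed
subset, then it is of general type.

ii) In an algebraically hyperbolic projective variety every subvariety of dimension at most three is of general
type.

iii) An algebraically hyperbolic smooth projective threefold has ample canonical bundle.
\end{corollary}

\prf Demailly's inequality bounds the degree of any map $B\to X$ in terms of the genus of $B$, by the Hurwitz
formula. So {\it i)} and {\it ii)} follow from Thm.\ \ref{general}. In {\it iii)} the canonical bundle is big and
there are no rational curves. It is then ample by Kodaira's lemma and the cone theorem \cite{KM}.\qed

\section{Rational curves and higher dimensions}

The genus $\gamma$ in Thm.\ \ref{main} is large and depends on the choices made in Sect.\ \ref{rigidsec}. The
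classical problem asks for genus zero.

\bigskip

{\bf Question.} --- Does every simply connected Calabi-Yau threefold contain curves of genus zero and unbounded
degree?

\bigskip

We do not obtain even one rational curve, and the present argument cannot give one. Apart from the last step of
the proof of Thm.\ \ref{main}, stability of $T_X$ is used only through semistability and the absence of vector
fields. The construction therefore also applies to \'etale quotients of abelian threefolds with trivial canonical
bundle and $H^1(X,\ko_X)=0$, and these contain no rational curves.

\bigskip

{\bf Problem.} --- Show that simply connected Calabi-Yau manifolds of dimension $n\geq4$ are not algebraically
hyperbolic.

\bigskip

Here maps of genus $\gamma\geq2$ have the negative expected dimension $(n-3)(1-\gamma)$. So the dimension count
of Sect.\ \ref{liftsec} no longer forces a lift to characteristic zero.

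\end{document}
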